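\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Lg}{\mathcal{L}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\vt}{\,\overline{\otimes}\,}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator*{\wlim}{w-lim}

\title[The isomorphism problem for noncommutative $L_p$-spaces]{Random walks, transference and the isomorphism problem for noncommutative $L_p$-spaces}
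\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\M$ be a $\mathrm{II}_1$ factor, $\N$ a finite von Neumann algebra and $2<p<\infty$. We show that a Banach space embedding of $L_p(\M)$ into $L_p(\N)$ produces $*$-homomorphisms from $\M$ into $\N\vt B(\ell_2)$, or into its opposite, with almost central vectors. They resemble the cocycle embeddings of Wang, Xia and Yao, and Fourier multipliers can be transferred along them. It follows that, for $1<p\neq2<\infty$, the space $L_p(\M)$ is isomorphic to the $L_p$-space of the hyperfinite $\mathrm{II}_1$ factor only when $\M$ is hyperfinite. In particular, this settles the isomorphism problem between the free group factors and the hyperfinite factor at the level of $L_p$. Moreover, amenability, the Haagerup property and the Cowling--Haagerup constant of an icc group $\Gamma$ are invariants of the Banach space $L_p(\Lg(\Gamma))$, and these spaces fall into uncountably many isomorphism classes.
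\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic question on noncommutative $L_p$-spaces is how much of a von Neumann algebra $\M$ can be recovered from the Banach space $L_p(\M)$ when $p\ne2$. For isometries the answer is known: by theorems of Yeadon \cite{Yea81} and Sherman \cite{She05}, the isometry class of $L_p(\M)$ determines $\M$ up to Jordan isomorphism. Isomorphisms are much more flexible. Haagerup, Rosenthal and Sukochev \cite{HRS03} proved that the infinite dimensional hyperfinite semifinite algebras give exactly thirteen isomorphism types, and that the $L_p$-spaces of the free group factors are all completely isomorphic. Their results leave open the first case beyond the hyperfinite class. Denote by $\R$ the hyperfinite $\mathrm{II}_1$ factor and by $\Lg(\Gamma)$ the von Neumann algebra of a group $\Gamma$.
\begin{center}
\emph{Is $L_p(\Lg(\mathbb F_2))$ isomorphic to $L_p(\R)$?}
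\end{center}
To the best of our knowledge, this has remained open for every $1<p\neq 2<\infty$, even for complete isomorphisms.

The difficulty is that these spaces have the same finite dimensional structure. Junge and Ruan \cite{JR03} showed that if $\Gamma$ has the approximation property and $\Lg(\Gamma)$ is QWEP, then $L_p(\Lg(\Gamma))$ has the completely contractive approximation property and is locally modelled on finite dimensional noncommutative $L_p$-spaces. Lafforgue and de la Salle \cite{LS11} found an invariant of a different kind, the failure of completely bounded approximation for $SL_3(\mathbb Z)$ and $p>4$; see \cite{Par25,Sal26,CCA26} for later developments. By the theorem of Junge and Ruan, this invariant cannot distinguish amenable groups, free groups and rank one lattices from one another.

At the level of von Neumann algebras these groups are distinguished by their Fourier multipliers, and multipliers on different groups are compared by transference. Cowling and Haagerup \cite{CH89} did this for lattices, and Jolissaint \cite{Jol00} for cocycles of probability measure preserving actions. Wang, Xia and Yao \cite{WXY25} gave the method an algebraic form. They encode a cocycle $\alpha:\Gamma\times X\to\Delta$ by a $*$-homomorphism
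\[
\iota:\Lg(\Gamma)\longrightarrow \Lg(\Delta)\vt\big(L_\infty(X)\rtimes\Gamma\big),
\]
apply a multiplier to the first leg, and return to $\Lg(\Gamma)$ by a conditional expectation.

The purpose of this paper is to show that a similar homomorphism exists as soon as the $L_p$-spaces are isomorphic, although no cocycle is given. Throughout, von Neumann algebras have separable predual and groups are countable. Let $\M$ be a $\mathrm{II}_1$ factor with unitary group $\U(\M)$, and let $\N$ be a finite von Neumann algebra. In the next definition, almost central vectors replace the finite invariant measure on $X$.

\begin{definition}\label{Def: prec}
We write $\M\preceq\N$ if, for every finite set $F\subset\U(\M)$ and every $\varepsilon>0$, there are a normal $*$-homomorphism $\iota:\M\to\N\vt B(\ell_2)$, not necessarily unital, and a unit vector $\xi=\iota(1)\xi\iota(1)$ in $L_2(\N\vt B(\ell_2))$ such that
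\[
\norm{\iota(u)\xi\iota(u)^*-\xi}_2<\varepsilon,\qquad u\in F.
\]
\end{definition}

This is a form of amenability for correspondences, in the sense of Popa \cite{Pop86} and Anantharaman-Delaroche \cite{AD95}. To treat both sides of $2$ together, we say that $L_p(\M)$ is \emph{dominated} by $L_p(\N)$ in either of the following cases:
\begin{itemize}
\item $2<p<\infty$ and $L_p(\M)$ is isomorphic to a subspace of $L_p(\N)$;
\item $1<p<2$ and $L_p(\M)$ is isomorphic to a quotient of $L_p(\N)$.
\end{itemize}
Isomorphic spaces dominate each other. No complete boundedness is assumed anywhere. Our results are grouped under four headings.

\subsection*{From Banach embeddings to $*$-homomorphisms}
The main result is the following.

\begin{theorem}\label{Thm: main}
Let $1<p\ne2<\infty$, let $\M$ be a $\mathrm{II}_1$ factor and let $\N$ be a finite von Neumann algebra. If $L_p(\M)$ is dominated by $L_p(\N)$, then $\M\preceq\N$ or $\M\preceq\N^{\op}$.
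\end{theorem}

In the commutative theory, one extracts a positive operator from an embedding $T$ by averaging $|T(xu)|^2$ over unimodular functions $u$; this idea is familiar from \cite{JMST79}. It requires an invariant mean, which the unitary group of a non-hyperfinite factor does not provide. We average along a random walk on $\U(\M)$ instead. The resulting form is only harmonic, but it becomes asymptotically invariant when its arguments are also multiplied by a long walk on the left. This is a relative of the double ergodicity of Poisson boundaries, due to Kaimanovich \cite{Kai03} for groups and to Das and Peterson \cite{DP22} for $\mathrm{II}_1$ factors. A weak limit then yields completely positive maps on $\M$. The main point is to prove that these maps are uniformly nondegenerate, and this is where $p\neq2$ is used. The proof occupies Sections~\ref{Sec: forms} and~\ref{Sec: construction}.

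\subsection*{The hyperfinite factor}
The first consequence answers the question above.

\begin{corollary}\label{Cor: hyperfinite}
Let $1<p\ne2<\infty$ and let $\M$ be a $\mathrm{II}_1$ factor. Then $L_p(\M)$ is dominated by $L_p(\R)$ if and only if $\M\cong\R$. In particular, for $2\le n\le\infty$, the space $L_p(\Lg(\mathbb F_n))$ is not isomorphic to $L_p(\R)$, and for $p>2$ it is not isomorphic to any subspace of $L_p(\R)$.
\end{corollary}

\subsection*{Transference of Fourier multipliers}
For group algebras, Theorem~\ref{Thm: main} lets us run a transference scheme resembling that of \cite{WXY25}. We denote the Cowling--Haagerup constant by $\Lambda_{\cb}$, and recall that a group is icc if it is nontrivial and its nontrivial conjugacy classes are infinite.

\begin{corollary}\label{Cor: groups}
Let $1<p\ne2<\infty$, and let $\Gamma$ and $\Delta$ be groups with $\Gamma$ icc. Assume that $L_p(\Lg(\Gamma))$ is dominated by $L_p(\Lg(\Delta))$. Then:
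\begin{enumerate}
\item if $\Delta$ is amenable, so is $\Gamma$;
\item if $\Delta$ has the Haagerup property, so does $\Gamma$;
\item $\Lambda_{\cb}(\Gamma)\le\Lambda_{\cb}(\Delta)$.
\end{enumerate}
\end{corollary}

For example, a lattice $\Gamma_n$ in $Sp(n,1)/\{\pm1\}$, $n\ge2$, is icc and has $\Lambda_{\cb}(\Gamma_n)=2n-1$ by \cite{CH89}, while $SL_3(\mathbb Z)$ is not weakly amenable. Hence, for every $1<p\neq2<\infty$, the Banach spaces
\[
L_p(\R),\quad L_p(\Lg(\mathbb F_2)),\quad L_p(\Lg(\Gamma_2)),\quad L_p(\Lg(\Gamma_3)),\ \dots,\quad L_p(\Lg(SL_3(\mathbb Z)))
\]
are pairwise non-isomorphic. Thus the non-isomorphism theorem of Cowling and Haagerup already holds for the $L_p$-spaces, with $p$ arbitrarily close to $2$.

\subsection*{Property (T)}
Under property (T), a Banach embedding gives an embedding of factors. We write $\N^t$ for the amplification of $\N$ by $t$.

\begin{corollary}\label{Cor: T}
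Let $1<p\ne2<\infty$.
\begin{enumerate}
\item Let $\Gamma$ be an icc group with property $(T)$ and $\N$ a $\mathrm{II}_1$ factor. If $L_p(\Lg(\Gamma))$ is dominated by $L_p(\N)$, then $\Lg(\Gamma)$ is isomorphic to a subfactor of $\N^t$ for some $0<t<\infty$.
\item The spaces $L_p(\Lg(\Gamma))$, with $\Gamma$ icc, fall into uncountably many isomorphism classes. There is no $\mathrm{II}_1$ factor $\N$ with separable predual such that $L_p(\N)$ dominates all of them.
\end{enumerate}
\end{corollary}

\section{Preliminary results and definitions}

\subsection{Noncommutative $L_p$-spaces and positive definite forms}
We refer to \cite{PX03} for noncommutative $L_p$-spaces. Each finite von Neumann algebra is equipped with a faithful normal tracial state $\tau$. The algebra $\B=\N\vt B(\ell_2)$ carries the trace $\Tr=\tau\otimes\mathrm{tr}$, and $\langle\xi,\eta\rangle=\Tr(\eta^*\xi)$ on $L_2(\B)$. We identify $\N$ with the corner $\N\otimes e_{11}$, which preserves all $L_p$-norms. We fix a free ultrafilter $\omega$ on $\mathbb N$.

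For $2\le p<\infty$ and $q=p/2$, Lust-Piquard's Khintchine inequality \cite{Lus86} states that, for independent random signs $\varepsilon_i$,
\begin{equation}\label{Eqn: Khintchine}
\E\Big\|\sum_i\varepsilon_ix_i\Big\|_p^2\ \simeq_p\ \max\Big\{\Big\|\sum_ix_ix_i^*\Big\|_q,\ \Big\|\sum_ix_i^*x_i\Big\|_q\Big\},
\end{equation}
and the inequality $\ge$ holds with constant $1$. We also use the Cauchy--Schwarz inequality: for $1\le q\le\infty$,
\begin{equation}\label{Eqn: CS}
\begin{pmatrix}y&z\\ z^*&y'\end{pmatrix}\ge0\quad\Longrightarrow\quad \norm{z}_q\le\norm{y}_q^{1/2}\norm{y'}_q^{1/2}.
\end{equation}
A \emph{form} is a map on $\M\times\M$ which is linear in the first variable and antilinear in the second. A form $\Phi$ with values in $L_q(\N)$ is \emph{positive definite} if all the finite matrices $[\Phi(x_i,x_j)]_{i,j}$ are positive.

The following version of Stinespring's theorem is standard.

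\begin{lemma}\label{Lem: Stinespring}
Let $\Psi:\M\to\B$ be normal and completely positive. There are a normal $*$-homomorphism $\iota:\M\to\B$ and $A=\iota(1)A\in\B$ such that $\Psi(x)=A^*\iota(x)A$.
\end{lemma}

\begin{proof}
The algebra $\B$ is the commutant of the right action of $\N$ on $H=L_2(\N)\otimes\ell_2$. The Stinespring space $\M\otimes_\Psi H$ is separable, and $\N$ acts normally on its second leg. It is therefore isomorphic to a right submodule of $H$. After this identification, the left action of $\M$ and the operator $A:\zeta\mapsto1\otimes\zeta$ commute with $\N$, so they belong to $\B$.
\end{proof}

\subsection{Random walks on unitary groups}\label{Subsec: walks}
Let $\M$ be a $\mathrm{II}_1$ factor. For each $d\ge2$ choose a projection $e_d\in\M$ of trace $1/d$. Let $G\subset\U(\M)$ be a countable subgroup which contains every $2e_d-1$ and is dense in $\U(\M)$ for $\norm{\cdot}_2$, hence for every $\norm{\cdot}_p$ with $p<\infty$. We can arrange that $G$ contains any given finite set of unitaries.

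Fix a probability measure $\mu$ with support $G$. Let $S_j=w_1\cdots w_j$, where the $w_i$ are independent with law $\mu$, and put
\[
\theta_n=\frac1n\sum_{j=1}^n\mu^{*j},\qquad\text{so that}\qquad \norm{\mu*\theta_n-\theta_n}_{\ell_1}=\norm{\theta_n*\mu-\theta_n}_{\ell_1}\le\frac2n .
\]
The notation $v\sim\theta_n$ means that $v$ is random with law $\theta_n$. Different letters always denote independent variables.

By strict convexity, a vector of $L_2(\M)$ fixed by $x\mapsto\sum_w\mu(w)wxw^*$ commutes with $G$, and so is a scalar. The same holds with $w^*$ in place of $w$. The mean ergodic theorem then gives, for $x\in\M$,
\begin{equation}\label{Eqn: ergodic}
\E_{v\sim\theta_n}\,vxv^*\to\tau(x)1,\qquad \E_{v\sim\theta_n}\,v^*xv\to\tau(x)1
\end{equation}
in $L_2(\M)$, and hence in $L_\rho(\M)$ for all $\rho<\infty$.

Let $1<\rho<\infty$. A bounded function $F$ from $G$ to a noncommutative $L_\rho$-space is \emph{harmonic} if $F(u)=\sum_w\mu(w)F(uw)$ for all $u$. Then $F(S_j)$ is a bounded martingale in a reflexive space, so it converges almost surely and in mean. Noncommutative $L_\rho$-spaces are uniformly convex of power type $\bar\rho=\max(\rho,2)$ \cite[Section 5]{PX03}. By Pisier's theorem \cite{Pis75}, it follows that
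\[
\sum_{j\geq1}\E\norm{F(S_{j+1})-F(S_j)}_\rho^{\bar\rho}\lesssim_\rho\sup_u\norm{F(u)}_\rho^{\bar\rho}.
\]
In particular, for every $w\in G$,
\begin{equation}\label{Eqn: martingale}
\E_{s\sim\theta_n}\norm{F(sw)-F(s)}_\rho\le C_\rho\,(n\mu(w))^{-1/\bar\rho}\,\sup_u\norm{F(u)}_\rho .
\end{equation}
We call a form $\Phi$ \emph{harmonic} if $\Phi(x,y)=\sum_w\mu(w)\Phi(xw,yw)$ for all $x,y\in\M$.

\subsection{Fourier multipliers}
For a function $m$ on a group $\Gamma$, let $T_m:\lambda_g\mapsto m(g)\lambda_g$, and let $\norm{m}_{\cb}$ be the completely bounded norm of $T_m$ on $\Lg(\Gamma)$. If $m(s^{-1}t)=\langle\beta(t),\beta'(s)\rangle$ for Hilbert space valued maps $\beta,\beta'$, then $\norm{m}_{\cb}\le\sup\norm{\beta}\,\sup\norm{\beta'}$. Let $A(\Gamma)=\Lg(\Gamma)_*$ be the Fourier algebra.

The group $\Gamma$ is amenable, respectively has the Haagerup property, if and only if $1$ is a pointwise limit of positive definite functions in $A(\Gamma)$, respectively in $c_0(\Gamma)$. The constant $\Lambda_{\cb}(\Gamma)$ is the infimum of those $C$ for which $1$ is a pointwise limit of functions $m\in A(\Gamma)$ with $\norm m_{\cb}\le C$. For amenability and for $\Lambda_{\cb}$, one may equivalently use finitely supported functions. See \cite{BO08} for these facts.

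\section{Harmonic forms and their asymptotic invariance}\label{Sec: forms}

In this section and the next, we fix $2<p<\infty$, $q=p/2>1$ and an isomorphic embedding $T:L_p(\M)\to L_p(\N)$. We keep $G$, $\mu$ and $\theta_n$ as in Subsection~\ref{Subsec: walks}, and put $\N_1=\N\oplus\N^{\op}$. The first lemma replaces $T$ by a harmonic form.

\begin{lemma}\label{Lem: form}
There are a harmonic positive definite form $\Phi:\M\times\M\to L_q(\N_1)$ and constants $c,L>0$ such that
\begin{equation}\label{Eqn: form bounds}
\norm{\Phi(x,x)}_q\ge c\norm{x}_p^2,\qquad \Big\|\sum_i\Phi(x_i,x_i)\Big\|_q\le L\Big\|\sum_ix_ix_i^*\Big\|_q
\end{equation}
for all $x\in\M$ and all finite families $(x_i)$ in $\M$. In particular, $\norm{\Phi(x,y)}_q\le L\norm x_p\norm y_p$.
\end{lemma}

\begin{proof}
Put $V(x)=Tx\oplus(Tx)^{\op}\in L_p(\N_1)$. The norm of $\sum_iV(x_i)V(x_i)^*$ in $L_q(\N_1)$ is equivalent to the right-hand side of \eqref{Eqn: Khintchine} for the family $(Tx_i)$. Applying \eqref{Eqn: Khintchine} in $\N$ and in $\M$, we find $c,L>0$ with
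\begin{equation}\label{Eqn: V}
c\Big\|\sum_ix_ix_i^*\Big\|_q\le\Big\|\sum_iV(x_i)V(x_i)^*\Big\|_q\le L\max\Big\{\Big\|\sum_ix_ix_i^*\Big\|_q,\Big\|\sum_ix_i^*x_i\Big\|_q\Big\}.
\end{equation}
Since $L_q(\N_1)$ is reflexive, we may define
\[
\Phi(x,y)=\wlim_{n\to\omega}\ \E_{v\sim\theta_n}V(xv)V(yv)^* .
\]
This form is positive definite. It is harmonic because $\norm{\mu*\theta_n-\theta_n}_{\ell_1}\to0$.

By \eqref{Eqn: V}, every convex combination of the elements $V(xv)V(xv)^*$, $v\in G$, has norm at least $c\norm{xx^*}_q$. The element $\Phi(x,x)$ lies in the norm closure of these combinations, which gives the lower bound.

For the upper bound, apply \eqref{Eqn: V} to the family $(\theta_n(v)^{1/2}x_iv)_{i,v}$. Its row sum is $\sum_ix_ix_i^*$. By \eqref{Eqn: ergodic}, its column sum converges in $L_q(\M)$ to the scalar $\tau(\sum_ix_i^*x_i)$, which is at most $\norm{\sum_ix_ix_i^*}_q$. The last assertion follows from \eqref{Eqn: CS}.
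\end{proof}

We would like $\Phi(x,y)$ to depend only on $xy^*$. The next lemma gives a criterion for this. Its first three steps are close to Goldstein's description of orthogonal forms on $C^*$-algebras \cite{Gol93}; we give a direct proof.

\begin{lemma}\label{Lem: rigidity}
Let $B:\M\times\M\to\mathbb C$ be a harmonic form with $|B(x,y)|\le L\norm x_p\norm y_p$. Suppose that $B(u,u)=B(1,1)$ for all $u\in\U(\M)$. Then
\[
B(xw,yw)=B(x,y),\qquad x,y\in\M,\ w\in\U(\M).
\]
\end{lemma}

\begin{proof}
Write $B[x]=B(x,x)$. Call two partial isometries \emph{orthogonal} if they have orthogonal ranges and orthogonal supports.

\emph{Step 1.} Let $v,v'$ be orthogonal partial isometries. As $\M$ is finite, there is a partial isometry $v''$, orthogonal to both, such that $v+v'+v''$ is unitary. The function $(z,z')\mapsto B[zv+z'v'+v'']$ is constant on $\mathbb T^2$. Its coefficient of $z\overline{z'}$ is $B(v,v')$, so $B(v,v')=0$.

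Thus $B[\,\cdot\,]$ is additive on orthogonal partial isometries. In particular $B[v]=B[1]-B[v'']$ whenever $v''$ is orthogonal to $v$ and $v+v''$ is unitary. Hence $B[v]$ depends only on $e=vv^*$ and $e'=v^*v$. We denote it by $b(e,e')$; this is defined for any two projections of equal trace.

\emph{Step 2.} Let $e_1,e_2,e_1',e_2'$ be projections with a common trace. If $e_1\perp e_2$ and $e'_1\perp e'_2$, we can compute $b(e_1+e_2,e_1'+e_2')$ by additivity in two ways, and we get
\begin{equation}\label{Eqn: four terms}
b(e_1,e_1')-b(e_1,e_2')-b(e_2,e_1')+b(e_2,e_2')=0 .
\end{equation}
If the common trace is at most $1/3$, then \eqref{Eqn: four terms} holds without orthogonality. Indeed, choose projections $e_3\perp e_1\vee e_2$ and $e_3'\perp e_1'\vee e_2'$ of the same trace. Then add the four identities obtained by combining one of the pairs $(e_1,e_3)$, $(e_3,e_2)$ with one of the pairs $(e_1',e_3')$, $(e_3',e_2')$.

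\emph{Step 3.} Let $u,w\in\U(\M)$. By Step 2, the identity
\[
B[uxw]-B[ux]-B[xw]+B[x]=0
\]
holds when $x$ is a partial isometry with $\tau(x^*x)\le1/3$. By Step 1, it holds for linear combinations of pairwise orthogonal partial isometries of this kind. These combinations are norm dense in $\M$, so it holds for every $x$.

By polarization, the form $D_w(x,y)=B(xw,yw)-B(x,y)$ satisfies $D_w(ux,uy)=D_w(x,y)$. Since the unitaries span $\M$, this means that
\[
D_w(x,y)=\varphi_w(y^*x),\qquad\text{where }\varphi_w=D_w(\,\cdot\,,1).
\]

\emph{Step 4.} The functional $\varphi_w$ belongs to $L_p(\M)^*=L_{p'}(\M)$ and has norm at most $2L$. For $s,w\in G$ we have
\[
\varphi_{sw}(x)-\varphi_s(x)=D_w(xs,s)=\varphi_w(s^*xs).
\]
Since $\sum_w\mu(w)D_w=0$, the function $s\mapsto\varphi_s$ is harmonic. The same identity shows that $\norm{\varphi_{sw}-\varphi_s}_{p'}=\norm{\varphi_w}_{p'}$ for every $s$. Letting $n\to\infty$ in \eqref{Eqn: martingale}, we obtain $\varphi_w=0$. So $D_w=0$ for $w\in G$, and by density for all $w\in\U(\M)$.
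\end{proof}

We can now prove that $\Phi$ becomes invariant after a long walk on the left. The uniformity in $t$ and $t'$ will be essential.

\begin{proposition}\label{Prop: invariance}
For all $x,y\in\M$ and $w\in\U(\M)$,
\[
\lim_{n\to\infty}\ \sup_{t,t'\in G}\ \E_{s\sim\theta_n}\big\|\Phi(tsxw,t'syw)-\Phi(tsx,t'sy)\big\|_q=0 .
\]
\end{proposition}

\begin{proof}
Suppose not. By duality, there are $\eta>0$, integers $n_j\to\infty$, elements $t_j,t_j'\in G$ and functions $\psi_j$ from $G$ to the unit ball of $L_{q'}(\N_1)$ such that the forms
\[
B_j(x',y')=\E_{s\sim\theta_{n_j}}\tau\big(\psi_j(s)\,\Phi(t_jsx',t_j'sy')\big)
\]
satisfy $|B_j(xw,yw)-B_j(x,y)|\ge\eta$. The form $B=\lim_{j\to\omega}B_j$ is harmonic, and $|B(x',y')|\le L\norm{x'}_p\norm{y'}_p$.

For each $j$, the function $s\mapsto\Phi(t_js,t_j's)$ is harmonic and bounded by $L$. Hence \eqref{Eqn: martingale} gives $B(u,u)=B(1,1)$ for $u\in G$, and then for all $u\in\U(\M)$ by density. Lemma~\ref{Lem: rigidity} now yields $B(xw,yw)=B(x,y)$, a contradiction.
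\end{proof}

The last lemma of this section says that $\Phi(u,u')$ cannot be small for most pairs of unitaries. It is the only place where the lower bound in \eqref{Eqn: form bounds} is needed.

\begin{lemma}\label{Lem: overlap}
There are integers $d\ge2$, $n_0\ge1$ and a constant $\delta_0>0$ such that, for all $n\ge n_0$ and all $r_1,\dots,r_d\in G$,
\[
\binom d2^{-1}\sum_{i<j}\E_{v,v'\sim\theta_n}\norm{\Phi(r_iv,r_jv')}_q\ge\delta_0 .
\]
\end{lemma}

\begin{proof}
Since $q>1$, we can choose $d$ so large that
\begin{equation}\label{Eqn: choice of d}
\sqrt3\,L\,d^{\max(0,1-2/q)}\le\frac c2\,d^{1-1/q}.
\end{equation}
Put $e=e_d$ and $x_i=r_iv_ie$, where $v_1,\dots,v_d\sim\theta_n$. Then $\sum_ix_i^*x_i=de$. By \eqref{Eqn: Khintchine}, for every value of $(v_i)$ there is a choice of signs for which $y=\sum_i\pm x_i$ satisfies $\norm y_p^2\ge\norm{de}_q=d^{1-1/q}$. Expanding $\Phi(y,y)$ and using \eqref{Eqn: form bounds}, we get
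\begin{equation}\label{Eqn: expand}
c\,d^{1-1/q}\le L\Big\|\sum_ix_ix_i^*\Big\|_q+2\sum_{i<j}\norm{\Phi(x_i,x_j)}_q .
\end{equation}

Let $\bar e=\E_{v\sim\theta_n}vev^*$. By \eqref{Eqn: ergodic}, $\norm{\bar e}_2^2\le2/d^2$ for large $n$. In that case, by independence,
\[
\E\Big\|\sum_ix_ix_i^*\Big\|_2^2=1+\sum_{i\ne j}\tau(r_i\bar er_i^*\,r_j\bar er_j^*)\le1+d^2\norm{\bar e}_2^2\le3 .
\]
Also $\norm{\sum_ix_ix_i^*}_\infty\le d$. H\"older's inequality therefore gives
\[
\E\Big\|\sum_ix_ix_i^*\Big\|_q\le\sqrt3\,d^{\max(0,1-2/q)}.
\]
Taking expectations in \eqref{Eqn: expand} and using \eqref{Eqn: choice of d}, we obtain $\sum_{i<j}\E\norm{\Phi(x_i,x_j)}_q\ge c/4$.

It remains to remove the projection. The element $e$ is the average of $1$ and $2e-1$, which both lie in $G$. Put $\mu_0=\min\{\mu(1),\mu(2e-1)\}$. For $w\in\{1,2e-1\}$, the law of $v_iw$ is at most $\mu_0^{-1}\theta_n*\mu$. Hence
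\[
\E\norm{\Phi(x_i,x_j)}_q\le\mu_0^{-2}\Big(\E_{v,v'\sim\theta_n}\norm{\Phi(r_iv,r_jv')}_q+\frac{4L}n\Big).
\]
The lemma follows, with $\delta_0=c\mu_0^2/(8\binom d2)$ and $n_0$ large enough.
\end{proof}

\section{Construction of the $*$-homomorphisms}\label{Sec: construction}

In this section we prove Theorem~\ref{Thm: main}. We first normalize $\Phi$ to obtain a bounded kernel. We then use this kernel to build completely positive maps from $\M$ to $\B=\N_1\vt B(\ell_2)$, and finally we dilate these maps.

For $u,v\in G$, put
\[
f(u)=\Phi(u,u),\qquad h(u)=(1+f(u))^{-1},\qquad K(u,v)=h(u)\Phi(u,v)h(v).
\]
The kernel $K$ is positive definite and $0\le K(u,u)\le1$. By \eqref{Eqn: CS}, each $K(u,v)$ is a contraction in $\N_1$.

Index the basis of $\ell_2$ by $G$. The matrix $H=[\mu(u)^{1/2}K(u,v)\mu(v)^{1/2}]_{u,v}$ is a positive contraction in $\B$. The elements $a(u)=\mu(u)^{-1/2}(1\otimes e_{1u})H^{1/2}$ satisfy
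\begin{equation}\label{Eqn: a}
a(u)a(v)^*=K(u,v),\qquad \norm{a(u)}_\infty\le1,\qquad\norm{a(u)}_2\le1 .
\end{equation}

Given $\nu\ge1$ and a bounded function $F(t,t',s)$ on $G^3$, we write
\[
\E_\nu^\omega F=\lim_{k\to\omega}\ \lim_{k'\to\omega}\ \E_{t\sim\theta_k}\,\E_{t'\sim\theta_{k'}}\,\E_{s\sim\theta_\nu}\,F(t,t',s).
\]
This is a positive unital linear functional, so it satisfies Jensen's inequality. The next lemma carries the results of Section~\ref{Sec: forms} over to $K$.

\begin{lemma}\label{Lem: kernel}
The kernel $K$ has the following properties.
\begin{enumerate}
\item For $u,v,w\in G$,
\[
\norm{K(uw,v)-h(u)\Phi(uw,v)h(v)}_q\le\norm{f(uw)-f(u)}_q .
\]
\item For $v,v',w\in G$,
\[
\lim_{\nu\to\infty}\ \sup_{t,t'\in G}\ \E_{s\sim\theta_\nu}\norm{K(tsvw,t'sv'w)-K(tsv,t'sv')}_2=0 .
\]
\item There is $\delta_1>0$ such that, for all $n\ge n_0$ and $\nu\ge1$,
\[
\E^\omega_\nu\ \E_{v,v'\sim\theta_n}\norm{K(tsv,t'sv')}_2\ge\delta_1 .
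\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The resolvent identity reads
\[
h(uw)-h(u)=h(u)\big(f(u)-f(uw)\big)h(uw).
\]
So the difference in (1) equals $h(u)(f(u)-f(uw))K(uw,v)$.

(2) Since $\norm{h(uw)-h(u)}_\infty\le1$, the resolvent identity also gives
\[
\norm{h(uw)-h(u)}_{q'}^{q'}\le\norm{h(uw)-h(u)}_1\le\norm{f(uw)-f(u)}_q .
\]
By H\"older's inequality, for $u,u'\in G$,
\begin{multline*}
\norm{K(uw,u'w)-K(u,u')}_1\le\norm{\Phi(uw,u'w)-\Phi(u,u')}_q\\
+L\norm{f(uw)-f(u)}_q^{1/q'}+L\norm{f(u'w)-f(u')}_q^{1/q'} .
\end{multline*}
Take $u=tsv$ and $u'=t'sv'$. By Proposition~\ref{Prop: invariance}, the mean over $s$ of each term on the right tends to $0$, uniformly in $t,t'$. As $K$ is bounded, the same holds for the $L_2$-norm of the difference.

(3) Fix $n\ge n_0$ and $\nu$. Put
\[
I(k,k')=\E\norm{\Phi(tsv,t'sv')}_q,\qquad t\sim\theta_k,\ \ t'\sim\theta_{k'},\ \ s\sim\theta_\nu,\ \ v,v'\sim\theta_n .
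\]
Apply Lemma~\ref{Lem: overlap} to $r_i=t_is$ with $t_i\sim\theta_{k_i}$, and take expectations. This shows that the average of $I(k_i,k_j)$ over $i<j$ is at least $\delta_0$, for all $k_1,\dots,k_d$. Now let $k_d\to\omega$, then $k_{d-1}\to\omega$, and so on. Each term has the same limit, so
\begin{equation}\label{Eqn: iterated}
\E^\omega_\nu\ \E_{v,v'\sim\theta_n}\norm{\Phi(tsv,t'sv')}_q\ge\delta_0 .
\end{equation}

To pass from $\Phi$ to $K$, we need uniform integrability. For $R>0$, let $P_R(u)$ be the spectral projection of $f(u)$ for $[0,R]$, and put
\[
\varepsilon(R)=\sup_{j}\E\norm{(1-P_R(S_j))f(S_j)}_q .
\]
The function $f$ is harmonic, so $f(S_j)$ is a martingale, closed by its limit $f_\infty$. The map $y\mapsto\tau((y-R/2)_+^q)$ is convex on self-adjoint elements, and $y\le2(y-R/2)$ for real $y>R$. Jensen's inequality and dominated convergence give
\[
\varepsilon(R)^q\le2^q\,\E\,\tau\big((f_\infty-R/2)_+^q\big)\longrightarrow0\qquad(R\to\infty).
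\]

Let $u,u'\in G$ and $\gamma=\min(1,2/q)$. We have $\norm{K(u,u')}_q\le\norm{K(u,u')}_2^\gamma$, whence
\[
\norm{P_R(u)\Phi(u,u')P_R(u')}_q\le(1+R)^2\norm{K(u,u')}_2^{\gamma}.
\]
By \eqref{Eqn: CS},
\[
\norm{(1-P_R(u))\Phi(u,u')}_q\le L^{1/2}\norm{(1-P_R(u))f(u)}_q^{1/2},
\]
and similarly on the right. The laws of $tsv$ and $t'sv'$ are mixtures of the measures $\mu^{*j}$. So \eqref{Eqn: iterated} implies
\[
\delta_0\le(1+R)^2\Big(\E^\omega_\nu\ \E_{v,v'\sim\theta_n}\norm{K(tsv,t'sv')}_2\Big)^{\gamma}+2\sqrt{L\,\varepsilon(R)} .
\]
Choose $R$ such that the last term is at most $\delta_0/2$. This choice does not depend on $n$ or $\nu$, and (3) follows.
\end{proof}

We now define the completely positive maps. Fix $n\ge1$; in what follows, $v$ and $v'$ have law $\theta_n$. For $r\in G$ and $x\in\M$, put
\[
X_r(x)=\E_{v,v'}\ a(rv)^*h(rv)\,\Phi(rvx,rv')\,h(rv')a(rv')\ \in L_q(\B).
\]
This is linear in $x$, and $\norm{X_r(x)}_q\le L\norm x_p$. For $s\in G$, define
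\[
\Psi_{n,s}(x)=\wlim_{k\to\omega}\ \E_{t\sim\theta_k}X_{ts}(x)\ \in L_q(\B).
\]
For $r,w\in G$, we also set
\[
Y_{r,w}=\E_v\,a(rv)^*a(rvw),\qquad Z_{r,w}=\E_v\,a(rvw)^*a(rvw),\qquad Z_r=Z_{r,1}.
\]
By \eqref{Eqn: a}, these elements lie in the unit balls of both $\B$ and $L_1(\B)$.

\begin{proposition}\label{Prop: cp}
The map $\Psi_{n,s}$ is normal and completely positive from $\M$ to $\B$, and $\norm{\Psi_{n,s}(1)}_2\le1$. For $w\in G$ we have, weakly in $L_2(\B)$,
\begin{equation}\label{Eqn: Psi on G}
\Psi_{n,s}(w)=\wlim_{k\to\omega}\ \E_{t\sim\theta_k}\,Y_{ts,w}Z_{ts} .
\end{equation}
\end{proposition}

\begin{proof}
We use Proposition~\ref{Prop: invariance} with both fixed left factors equal to $1$. For $x,y\in\M$ and $z\in\U(\M)$ it gives
\begin{equation}\label{Eqn: balanced}
\E_{t\sim\theta_k}\norm{\Phi(txz^*,ty)-\Phi(tx,tyz)}_q\longrightarrow0\qquad(k\to\infty).
\end{equation}
The expression inside the norm is antilinear in $z$, so \eqref{Eqn: balanced} holds for all $z\in\M$.

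By \eqref{Eqn: a}, $Y_{r,w}Z_r=\E_{v,v'}\,a(rv)^*K(rvw,rv')a(rv')$. Hence Lemma~\ref{Lem: kernel}(1) gives
\[
\norm{X_r(w)-Y_{r,w}Z_r}_q\le\E_v\norm{f(rvw)-f(rv)}_q .
\]
For $r=ts$ and $t\sim\theta_k$, the mean of the right-hand side tends to $0$ by \eqref{Eqn: balanced}. This proves \eqref{Eqn: Psi on G} weakly in $L_q(\B)$. The sequence there is bounded in $L_1(\B)\cap\B$, so the limit also holds weakly in $L_2(\B)$. Taking $w=1$, we find $0\le\Psi_{n,s}(1)\le1$ and $\norm{\Psi_{n,s}(1)}_2\le1$.

Let $x_1,\dots,x_l\in\M$. By \eqref{Eqn: balanced} and dominated convergence in $(v,v')$, the matrix $[\Psi_{n,s}(x_ix_j^*)]_{i,j}$ is the weak limit of the matrices
\[
\Big[\E_{t\sim\theta_k}\E_{v,v'}\ a(tsv)^*h(tsv)\,\Phi(tsvx_i,tsv'x_j)\,h(tsv')a(tsv')\Big]_{i,j}.
\]
These are positive, because $\Phi$ is positive definite. Every positive matrix over $\M$ is a sum of matrices $[x_ix_j^*]_{i,j}$, so $\Psi_{n,s}$ is completely positive. As $\Psi_{n,s}(1)\le1$, it takes values in $\B$. It is normal because $\norm{\Psi_{n,s}(x)}_q\le L\norm x_p$.
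\end{proof}

A weak limit may well vanish. The following estimate shows that, on average, these do not.

\begin{proposition}\label{Prop: nondegenerate}
There is $0<\delta<1$ with the following property. For every finite set $F\subset G$ there are $n$ and $\nu$ such that
\[
\E_{s\sim\theta_\nu}\norm{\Psi_{n,s}(w)}_2^2\ge\delta,\qquad w\in F.
\]
\end{proposition}

\begin{proof}
Let $n\ge n_0$. Put $r=ts$ and $r'=t's$. By \eqref{Eqn: Psi on G},
\begin{equation}\label{Eqn: norm of Psi}
\E_{s\sim\theta_\nu}\norm{\Psi_{n,s}(w)}_2^2=\E^\omega_\nu\ \Tr\big(Z_r\,Y_{r,w}^*Y_{r',w}\,Z_{r'}\big).
\end{equation}
Here the sum over $s$ commutes with the ultralimits because $\theta_\nu$ is summable. We shall show that $Y_{r,w}^*Y_{r',w}$ is close to $Z_rZ_{r'}$. The errors are measured by
\[
\kappa_w(r,r')=\E_{v,v'}\norm{K(rvw,r'v'w)-K(rv,r'v')}_2\le2 .
\]
By Lemma~\ref{Lem: kernel}(2) and dominated convergence, for fixed $n$ and $w$,
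\begin{equation}\label{Eqn: kappa}
\lim_{\nu\to\infty}\ \sup_{t,t'\in G}\ \E_{s\sim\theta_\nu}\kappa_w(ts,t's)=0 .
\end{equation}

First, \eqref{Eqn: a} gives
\begin{align*}
Y_{r,w}^*Y_{r',w}&=\E_{v,v'}\,a(rvw)^*K(rv,r'v')\,a(r'v'w),\\
Z_{r,w}Z_{r',w}&=\E_{v,v'}\,a(rvw)^*K(rvw,r'v'w)\,a(r'v'w).
\end{align*}
The $L_2$-distance between these two elements is at most $\kappa_w(r,r')$. Therefore
\begin{equation}\label{Eqn: YY}
\norm{Y_{r,w}^*Y_{r',w}-Z_rZ_{r'}}_2\le\kappa_w(r,r')+\norm{Z_{r,w}-Z_r}_2+\norm{Z_{r',w}-Z_{r'}}_2 .
\end{equation}

Next we compare $Z_{r,w}$ with $Z_r$. We have
\[
\norm{Z_{r,w}}_2^2=\E_{v,v'}\norm{K(rvw,rv'w)}_2^2\le\norm{Z_r}_2^2+2\kappa_w(r,r).
\]
Moreover,
\[
\Big\|\sum_w\mu(w)Z_{r,w}-Z_r\Big\|_2\le\norm{\theta_n*\mu-\theta_n}_{\ell_1}\le\frac2n .
\]
Expanding the square, we deduce that
\begin{equation}\label{Eqn: ZZ}
\sum_w\mu(w)\norm{Z_{r,w}-Z_r}_2^2\le\frac4n+2\sum_w\mu(w)\kappa_w(r,r).
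\end{equation}
The same holds for $r'$. Combining \eqref{Eqn: kappa}, \eqref{Eqn: YY} and \eqref{Eqn: ZZ}, we get
\begin{equation}\label{Eqn: error}
\limsup_{\nu\to\infty}\ \E^\omega_\nu\norm{Y_{r,w}^*Y_{r',w}-Z_rZ_{r'}}_2\le\frac4{\sqrt{n\mu(w)}} .
\end{equation}

Finally we bound the main term, which is $\Tr(Z_r^2Z_{r'}^2)=\norm{Z_rZ_{r'}}_2^2$. Since $\Tr(Z_{r'})\le1$ and $\norm{Z_r}_2\le1$, two applications of the Cauchy--Schwarz inequality give
\[
\Tr(Z_rZ_{r'})^2\le\Tr(Z_r^2Z_{r'})\le\norm{Z_rZ_{r'}}_2 .
\]
On the other hand, $\Tr(Z_rZ_{r'})=\E_{v,v'}\norm{K(rv,r'v')}_2^2$. By Lemma~\ref{Lem: kernel}(3) and Jensen's inequality,
\[
\E^\omega_\nu\norm{Z_rZ_{r'}}_2^2\ge\delta_1^8 .
\]
As $\norm{Z_{r'}Z_r}_2\le1$, it follows from \eqref{Eqn: norm of Psi} and \eqref{Eqn: error} that
\[
\liminf_{\nu\to\infty}\ \E_{s\sim\theta_\nu}\norm{\Psi_{n,s}(w)}_2^2\ge\delta_1^8-\frac4{\sqrt{n\mu(w)}} .
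\]
Put $\delta=\delta_1^8/2$. It suffices to choose first $n$, and then $\nu$, large enough in terms of $F$.
\end{proof}

We now have everything needed for the main theorem. The passage from a uniform lower bound on $L_2$-norms to almost central vectors is in the spirit of Popa's intertwining technique \cite{Pop06}.

\begin{proof}[Proof of Theorem~\ref{Thm: main}]
By duality we may assume that $p>2$, so that we are in the setting above. Let $F\subset\U(\M)$ be finite, and choose $G$ containing $F$. Let $\chi$ be a symmetric probability measure with support $F\cup F^{-1}\cup\{1\}$ and $\chi(1)\ge1/2$.

Fix $j\ge1$ and apply Proposition~\ref{Prop: nondegenerate} to the support of $\chi^{*j}$. Averaging over $w$ and then choosing $s$, we obtain a map $\Psi=\Psi_{n,s}$ with
\[
\sum_w\chi^{*j}(w)\norm{\Psi(w)}_2^2\ge\delta .
\]
Write $\Psi(x)=A^*\iota(x)A$ as in Lemma~\ref{Lem: Stinespring}. The formula $\sigma(w)\xi=\iota(w)\xi\iota(w)^*$ defines a unitary representation of $G$ on $\iota(1)L_2(\B)\iota(1)$. The vector $\zeta=AA^*$ lies in this space, and
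\[
\norm\zeta_2=\norm{\Psi(1)}_2\le1,\qquad \norm{\Psi(w)}_2^2=\langle\sigma(w)\zeta,\zeta\rangle .
\]
So the positive contraction $\sigma(\chi)=\sum_w\chi(w)\sigma(w)$ satisfies $\norm{\sigma(\chi)}^j\ge\delta$. Hence there is a unit vector $\xi$ with $\langle\sigma(\chi)\xi,\xi\rangle\ge\delta^{2/j}$. For this vector,
\[
\sum_w\chi(w)\norm{\iota(w)\xi\iota(w)^*-\xi}_2^2\le2(1-\delta^{2/j}).
\]
Since $\delta$ does not depend on $j$, the right-hand side is arbitrarily small for large $j$.

Both $\iota$ and $\xi$ split along the decomposition $\N_1=\N\oplus\N^{\op}$. One of the two components of $\xi$ is nonzero and satisfies the same inequality after normalization. Thus, for every pair $(F,\varepsilon)$, the condition of Definition~\ref{Def: prec} is met by $\N$ or by $\N^{\op}$. These pairs form a directed set, so one of the two algebras meets the condition for all of them.
\end{proof}

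\begin{remark}
For $p<2$, Theorem~\ref{Thm: main} covers quotients, and in particular complemented subspaces. We make no claim about arbitrary subspaces in that range, about $p=1$, or about algebras of type III.
\end{remark}

\section{Applications}

We now deduce the three corollaries from Theorem~\ref{Thm: main}. Passing to opposite algebras shows that $\M\preceq\N^{\op}$ is equivalent to $\M^{\op}\preceq\N$. Since $\Lg(\Gamma)\cong\Lg(\Gamma)^{\op}$, the conclusion of the theorem for $\M=\Lg(\Gamma)$ is simply $\Lg(\Gamma)\preceq\N$.

\subsection{The hyperfinite factor}
We use Connes' theorem in the following form: a $\mathrm{II}_1$ factor is isomorphic to $\R$ if and only if $\norm{\sum_{i=1}^lu_i\otimes\overline{u_i}}_{\min}=l$ for all $l$ and all unitaries $u_1,\dots,u_l$ in it; see \cite{Con76} and \cite[Lemma 2.2]{Haa85}.

\begin{proof}[Proof of Corollary~\ref{Cor: hyperfinite}]
Suppose that $L_p(\M)$ is dominated by $L_p(\R)$. Since $\R\cong\R^{\op}$, Theorem~\ref{Thm: main} gives $\M\preceq\R$. Take $\iota$ and $\xi$ as in Definition~\ref{Def: prec} for $F=\{u_1,\dots,u_l\}$ and $\varepsilon>0$. The algebra $\B=\R\vt B(\ell_2)$ is semidiscrete, so its left-right action on $L_2(\B)$ is contractive for the minimal tensor norm. Hence
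\[
\Big\|\sum_iu_i\otimes\overline{u_i}\Big\|_{\min}\ge\Big\|\sum_i\iota(u_i)\otimes\overline{\iota(u_i)}\Big\|_{\min}\ge\Big\|\sum_i\iota(u_i)\xi\iota(u_i)^*\Big\|_2\ge l(1-\varepsilon).
\]
Therefore $\M\cong\R$. The converse is trivial, and the free group factors are not hyperfinite.
\end{proof}

\subsection{Transference of Fourier multipliers}
Let $\Gamma$ and $\Delta$ be groups, and put $\B=\Lg(\Delta)\vt B(\ell_2)$. Let $\iota:\Lg(\Gamma)\to\B$ be a normal $*$-homomorphism, and write $\iota_g=\iota(\lambda_g)$. Let $\xi\in\Lg(\Delta)\otimes M_l$ be a finite matrix with $\norm\xi_2\le1$. To a symbol $m$ on $\Delta$ with $\norm m_{\cb}<\infty$ we associate the symbol
\begin{equation}\label{Eqn: transferred}
\widetilde m(g)=\big\langle(T_m\otimes\id)(\iota_g)\,\xi,\ \xi\,\iota_g\big\rangle,\qquad g\in\Gamma .
\end{equation}
This resembles the formula of \cite{WXY25}, with $\xi$ playing the role of the conditional expectation. Indeed, replace $B(\ell_2)$ by $L_\infty(X)\rtimes\Gamma$, let $\iota$ be the embedding given by a cocycle $\alpha$, and take $\xi=1$. Then \eqref{Eqn: transferred} is the mean of $m(\alpha(g,x))$ over $x\in X$.

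Transference along correspondences goes back to \cite{AD95}, and similar formulas were used for von Neumann equivalence in \cite{Ish24,Bat23}. We include the short proof of what we need.

\begin{proposition}\label{Prop: transference}
The map $m\mapsto\widetilde m$ has the following properties.
\begin{enumerate}
\item $\norm{\widetilde m}_{\cb}\le\norm m_{\cb}$, and $\widetilde m$ is positive definite if $m$ is.
\item If $m$ is finitely supported, then $\widetilde m\in A(\Gamma)$. If $m\in c_0(\Delta)$, then $\widetilde m\in c_0(\Gamma)$.
\item If $m_j\to1$ pointwise and $\sup_j\norm{m_j}_{\cb}<\infty$, then $\widetilde{m_j}(g)\to\langle\iota_g\xi\iota_g^*,\xi\rangle$ for every $g\in\Gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\B$ act on $L_2(\B)$ by left multiplication. By Wittstock's theorem, $T_m\otimes\id=W_1^*\pi(\cdot)W_2$ for a representation $\pi$ of $\B$ and operators with $\norm{W_1}\norm{W_2}\le\norm m_{\cb}$. If $m$ is positive definite, we may take $W_1=W_2$. Right multiplications commute with $\B$, so
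\begin{align*}
\widetilde m(s^{-1}t)&=\big\langle(T_m\otimes\id)(\iota_s^*\iota_t)\,\xi\iota_t^*,\ \xi\iota_s^*\big\rangle\\
&=\big\langle\pi(\iota_t)W_2(\xi\iota_t^*),\ \pi(\iota_s)W_1(\xi\iota_s^*)\big\rangle .
\end{align*}
Both assertions follow.

(2) Let $P$ be the unit of $\Lg(\Delta)\otimes M_l$, and put $\Theta(x)=P\iota(x)P$. Since $\xi=P\xi P$,
\begin{equation}\label{Eqn: compressed}
\widetilde m(g)=\Tr\big(\iota_g^*\,\xi^*\,(T_m\otimes\id)(\Theta(\lambda_g))\,\xi\big).
\end{equation}
If $m$ is finitely supported, the map $x\mapsto\xi^*(T_m\otimes\id)(\Theta(x))\xi$ is normal and of finite rank. So it has the form $\sum_i\phi_i(x)b_i$ with $\phi_i\in\Lg(\Gamma)_*$ and $b_i\in L_1(\B)$. Then $\widetilde m(g)=\sum_i\phi_i(\lambda_g)\Tr(\iota_g^*b_i)$ is a finite sum of products of elements of $A(\Gamma)$.

If $m\in c_0(\Delta)$, then $T_m\otimes\id$ is compact on $L_2(\Lg(\Delta)\otimes M_l)$. By normality, $\Theta(\lambda_g)\to0$ weakly in this space as $g\to\infty$. Hence $\widetilde m(g)\to0$ by \eqref{Eqn: compressed}.

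(3) The operators $T_{m_j}\otimes\id$ converge strongly to the identity on $L_2(\Lg(\Delta)\otimes M_l)$. The claim follows from \eqref{Eqn: compressed}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor: groups}]
By Theorem~\ref{Thm: main}, $\Lg(\Gamma)\preceq\Lg(\Delta)$. Let $F\subset\Gamma$ be finite and $\varepsilon>0$. Approximating the vector of Definition~\ref{Def: prec} by finite matrices, we find $\iota$ and $\xi$ as above such that
\[
|\langle\iota_g\xi\iota_g^*,\xi\rangle-1|<\varepsilon,\qquad g\in F.
\]
Let $m_j\to1$ pointwise on $\Delta$. In the three cases we take, respectively,
\begin{itemize}
\item $m_j$ finitely supported and positive definite;
\item $m_j\in c_0(\Delta)$ positive definite;
\item $m_j$ finitely supported with $\norm{m_j}_{\cb}\le C$, for a given $C>\Lambda_{\cb}(\Delta)$.
\end{itemize}
For large $j$, Proposition~\ref{Prop: transference} gives $|\widetilde{m_j}-1|<\varepsilon$ on $F$. Moreover, $\widetilde{m_j}$ is, respectively, a positive definite element of $A(\Gamma)$, a positive definite element of $c_0(\Gamma)$, or an element of $A(\Gamma)$ with $\norm{\widetilde{m_j}}_{\cb}\le C$. As $F$ and $\varepsilon$ are arbitrary, the corollary follows.
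\end{proof}

\subsection{Property (T)}
We shall use the following theorem of Ozawa \cite{Oza04}, which relies on a construction of Gromov and Olshanskii. There is an uncountable family $(\Gamma_i)_{i\in I}$ of infinite simple groups with property (T) such that, for every $\mathrm{II}_1$ factor with separable predual, only countably many $\Gamma_i$ embed in its unitary group. These groups are finitely generated, infinite and simple, so they are icc.

\begin{proof}[Proof of Corollary~\ref{Cor: T}]
(1) By Theorem~\ref{Thm: main}, $\Lg(\Gamma)\preceq\N$. Put $\B=\N\vt B(\ell_2)$, and apply Definition~\ref{Def: prec} to a Kazhdan pair for $\Gamma$. We obtain $\iota$ and a nonzero vector $\eta\in\iota(1)L_2(\B)\iota(1)$ which commutes with every $\iota(\lambda_g)$. For small $\beta>0$, the spectral projection $e$ of $|\eta|$ for $(\beta,\infty)$ is nonzero. It has finite trace, satisfies $e\le\iota(1)$, and commutes with the range of $\iota$. Then $x\mapsto\iota(x)e$ is a unital normal embedding of the factor $\Lg(\Gamma)$ into $e\B e\cong\N^{\Tr(e)}$.

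(2) Let $\N$ be a $\mathrm{II}_1$ factor. Each $\N^t$ embeds in $(\N\vt\R)^t\cong\N\vt\R$. By (1), if $L_p(\N)$ dominates $L_p(\Lg(\Gamma_i))$, then $\Gamma_i$ embeds in $\U(\N\vt\R)$. This happens for only countably many $i$, which proves the second assertion. Taking $\N=\Lg(\Gamma_j)$ shows that each isomorphism class contains only countably many of the spaces $L_p(\Lg(\Gamma_i))$, which proves the first.
\end{proof}

\begin{remark}
If $\N\cong\N\vt\R$, then $\N^t\cong\N$ for all $t$, and the $L_p$-space of a subfactor is always complemented. For such $\N$ and for $\Gamma$ icc with property (T), Corollary~\ref{Cor: T} is therefore an equivalence: $L_p(\Lg(\Gamma))$ is dominated by $L_p(\N)$ if and only if $\Lg(\Gamma)$ is isomorphic to a subfactor of $\N$.
\end{remark}

\end{document}
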